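\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open Problem}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inn}{int}

\title{\bfseries Random polytopes in products of convex bodies:\\ Exact asymptotics and limit theorems}
\author{Claude}
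\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the convex hull of $n$ random points in a product of convex bodies, where the density behaves in each factor like a power $\beta_i>-1$ of the distance to the boundary. For products of balls and $\beta_i\ge0$, Besau, Gusakova and Th\"ale found the order of the expected number of facets. We find the exact asymptotics of the expectation and the variance of every face number, for all $\beta_i>-1$ and without any smoothness of the factors. The main tool is a Hardy-type inequality for the caps of a convex body. It also shows that, for uniform points in an arbitrary convex body of any dimension, the variance of each face number has the order of its mean, and that the face numbers and the volume satisfy a central limit theorem.
\end{abstract}

\section{Introduction and results}

\subsection{Motivation and background}

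Let $P_n$ be the convex hull of $n$ independent uniform points in a convex body $K\subset\RR^d$ of volume one, and let $f_j(P_n)$ be the number of its $j$-dimensional faces. The order of $\EE f_j(P_n)$ is $n$ times the volume of the wet part of $K$, which is the union of all caps of volume $1/n$ \cite{Ba,BL}. Exact asymptotics are known for two kinds of containers. For bodies of class $C^2_+$ the expectation is asymptotic to a multiple of $n^{(d-1)/(d+1)}$, and for polytopes to a multiple of $(\ln n)^{d-1}$ \cite{AW,Re1}. For $j=0$, Sch\"utt \cite{Sch} removed the smoothness assumption from the first result, see also \cite{BFH}.

Products of balls lie between these cases. Dwyer \cite{Dw} studied the growth rates for the uniform distribution on $B_2^{d_1}\times\dots\times B_2^{d_m}$. Besau, Gusakova and Th\"ale \cite{BGT} considered block-beta distributions, whose density is proportional to $\prod_i(1-\|x_i\|^2)^{\beta_i}$. With $k_i:=(d_i+\beta_i)/(1+\beta_i)$, they proved for $\beta_1,\dots,\beta_m\ge0$ that
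\begin{equation}\label{eq:BGT}
\EE f_{d-1}(P_n)\asymp n^{\frac{k_{\max}-1}{k_{\max}+1}}(\ln n)^{\#k_{\max}-1},
\end{equation}
where $\#k_{\max}$ is the number of maximal $k_i$. They conjectured that \eqref{eq:BGT} extends to all face numbers, to all $\beta_i>-1$, to smooth factors and to Poisson samples. They also asked for the limiting constant, the variance and a central limit theorem. For a single ball the constants are given in \cite{KTZ} and fluctuations are studied in \cite{FG}.

Fluctuations are well understood for smooth bodies \cite{CY1,LSY,Re2,Vu} and for polytopes \cite{BR2,CY2}. B\'ar\'any and Reitzner \cite{BR1} bounded the variances from below for every convex body in terms of the wet part, and conjectured that their bound gives the true order. In the plane, Pardon \cite{Pa} proved this together with a central limit theorem, and Th\"ale \cite{Th} recently obtained the optimal rate. According to \cite{Th}, the central limit theorem for general bodies is open for $d\ge3$, with products of balls already showing the difficulty.

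\subsection{Principal results}

Let $K_i\subset\RR^{d_i}$, $i\in\{1,\dots,m\}$, be arbitrary convex bodies, let $K:=K_1\times\dots\times K_m$, and assume $d:=\sum_id_i\ge2$. Put $\delta_i(x):=\dist(x,\partial K_i)$. Let $\mu_i$ be a probability measure on $K_i$ with density
\[
g_i\,\delta_i^{\beta_i},\qquad \beta_i>-1,\qquad g_i:K_i\to(0,\infty)\text{ continuous},
\]
and let $\mu:=\mu_1\otimes\dots\otimes\mu_m$. We write $\cX_n$ for a sample of $n$ independent points with law $\mu$, and $\eta_n$ for a Poisson process with intensity measure $n\mu$. From now on $P_n$ is the convex hull of $\cX_n$ or of $\eta_n$. Unless stated otherwise, the results hold in both models. Set
\[
\alpha_i:=\frac{d_i+1}2+\beta_i,\qquad \theta_i:=\frac{d_i-1}{2\alpha_i}=\frac{k_i-1}{k_i+1},\qquad \theta:=\max_i\theta_i<1 .
\]
Let $I:=\{i:\theta_i=\theta\}$ and $r:=\#I$, and let $J$ be the set of the remaining indices. We write $K_J$ and $\mu_J$ for the products over $J$; integrals over $K_J$ are omitted if $J=\emptyset$. For $i\in I$ we define the weighted affine surface area
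\[
\Omega_i:=\int_{\partial K_i}g_i(z)^{\theta}\kappa_i(z)^{\frac{1-\theta}2}\,\dd z ,
\]
where $\kappa_i$ is the generalised Gauss curvature and $\dd z$ is surface measure. If $d_i=1$, then $\kappa_i:=1$ and $\dd z$ is counting measure.

The constants come from a limit model in which the factors in $I$ become paraboloids. Let
\[
\Pi_i:=\{(y,s)\in\RR^{d_i-1}\times\RR:s\ge\|y\|^2/2\},\qquad \nu_i(\dd y\,\dd s):=(s-\|y\|^2/2)^{\beta_i}\,\dd y\,\dd s .
\]
Put $\Pi:=\prod_{i\in I}\Pi_i\times K_J$, $\nu:=\bigotimes_{i\in I}\nu_i\otimes\mu_J$ and $\be:=((0,1))_{i\in I}$. Let $\zeta_\lambda$ be a Poisson process on $\Pi$ with intensity measure $\lambda\nu$. For a point set $\omega$, let $\xi_j(x,\omega)$ be the number of $j$-faces of $\co(\omega\cup\{x\})$ that have $x$ as a vertex. For infinite $\omega$, a facet means a set of $d$ points whose affine hull bounds an empty open half-space, and a $j$-face means a set of $j+1$ points of a facet.

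\begin{theorem}\label{thm:main}
For every $j\in\{0,\dots,d-1\}$,
\[
\lim_{n\to\infty}\frac{\EE f_j(P_n)}{n^\theta(\ln n)^{r-1}}=c_j\prod_{i\in I}\Omega_i
\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{\Var f_j(P_n)}{n^\theta(\ln n)^{r-1}}=\sigma_j^2\prod_{i\in I}\Omega_i .
\]
The constants $c_j,\sigma_j^2\in(0,\infty)$ depend only on $j$, $(d_i,\beta_i)_{i\in I}$ and $\mu_J$, and
\begin{equation}\label{eq:cj}
c_j=\frac1{(j+1)\,(r-1)!\,\prod_{i\in I}\alpha_i}\int_{K_J}\int_0^\infty\EE\,\xi_j\big((\be,x_J),\zeta_\lambda\big)\,\lambda^{-\theta}\,\dd\lambda\,\mu_J(\dd x_J).
\end{equation}
\end{theorem}

For the block-beta distribution one has
\[
\Omega_i=\frac{2\pi^{d_i/2}}{\Gamma(d_i/2)}\bigg(\frac{2^{\beta_i}\Gamma(d_i/2+\beta_i+1)}{\pi^{d_i/2}\Gamma(\beta_i+1)}\bigg)^{\theta}>0 .
\]
So Theorem \ref{thm:main} turns \eqref{eq:BGT} into a limit relation, for all $j$ and all $\beta_i>-1$. The facet constant can be made more explicit, and the missed volume can be treated in the same way.

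\begin{corollary}\label{cor:main}
\textup{(A)} We have
\[
c_{d-1}=\frac{\Gamma(d-\theta)\,\mathcal I}{d!\,(r-1)!\,\prod_{i\in I}\alpha_i},\qquad
\mathcal I:=\int_{K_J}\int_{\Pi^{d-1}}\nu(H)^{\theta-d}\,\nu(\dd x_2)\cdots\nu(\dd x_d)\,\mu_J(\dd x_J).
\]
Here $H$ is the half-space of finite $\nu$-measure whose boundary contains $(\be,x_J),x_2,\dots,x_d$, and the integrand is zero if there is none. If $J=\emptyset$ and $\bar\alpha:=\sum_i\alpha_i$, then
\begin{equation}\label{eq:balanced}
\mathcal I=\bar\alpha^{\,d}\bigg(\frac{(2\pi)^{(d-m)/2}\prod_i\Gamma(\beta_i+1)}{\Gamma(\bar\alpha+1)}\bigg)^{\theta}\,\EE|\det(Z_1,\dots,Z_d)| .
\end{equation}
The $Z_l$ are independent copies of $(\sqrt{2S_i}\,Y_i,S_i)_{i\le m}$. Here $S$ is Dirichlet distributed with parameters $\alpha_1,\dots,\alpha_m$, the point $Y_i\in B_2^{d_i-1}$ has density proportional to $(1-\|y\|^2)^{\beta_i}$, and $S,Y_1,\dots,Y_m$ are independent.

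\textup{(B)} Let $\alpha:=\max_i\alpha_i$ and $I':=\{i:\alpha_i=\alpha\}$. There is $c\in(0,\infty)$, depending only on $(d_i,\beta_i)_{i\in I'}$ and $(\mu_i)_{i\notin I'}$, such that
\[
\lim_{n\to\infty}\frac{\EE\operatorname{Vol}_d(K\setminus P_n)}{n^{-1/\alpha}(\ln n)^{\#I'-1}}=c\prod_{i\in I'}\int_{\partial K_i}g_i^{-1/\alpha}\kappa_i^{1/(2\alpha)}\,\dd z .
\]
\end{corollary}

In the uniform planar case, \eqref{eq:balanced} gives the classical values $c_1=(2/3)^{1/3}\Gamma(5/3)$ for the disc and $\EE f_1(P_n)\sim\frac83\ln n$ for the square. The sets $I$ and $I'$ can differ. For $(d_1,d_2)=(2,1)$ and $(\beta_1,\beta_2)=(0,1)$ the first factor governs the face numbers and the second governs the volume.

Our last result remains informative when some $\Omega_i$ vanishes. Put $F_j:=f_j(P_n)$ for $j<d$ and $F_d:=n\mu(K\setminus P_n)$. Let
\[
v(x):=\mu\big(K\cap(2x-K)\big),\qquad W_n:=n\,\mu\{v\le1/n\}.
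\]
By Lemma \ref{lem:caps} below, $W_n/n$ has the order of the $\mu$-content of the wet part. We write $d_W$ for the Wasserstein distance and $Z$ for a standard Gaussian variable.

\begin{theorem}\label{thm:clt}
There are $C,\gamma,n_0\in(0,\infty)$ such that, for $n\ge n_0$ and $j\in\{0,\dots,d\}$, both $\EE F_j$ and $\Var F_j$ lie in $[W_n/C,\,CW_n]$, and
\[
d_W\bigg(\frac{F_j-\EE F_j}{\sqrt{\Var F_j}},Z\bigg)\le C\,W_n^{-\gamma}.
\]
If $\mu$ is the uniform distribution on any convex body in $\RR^d$, then $C,\gamma,n_0$ depend only on $d$. If every $K_i$ is of class $C_+^2$ or an interval, one may take $\gamma=1/2$ in the Poisson model, with $C$ depending on $\mu$.
\end{theorem}

We have $W_n\to\infty$ whenever $\prod_{i\in I}\Omega_i>0$, by Theorem \ref{thm:main}. In the uniform case $W_n\gtrsim(\ln n)^{d-1}$ for every $K$ \cite{BL}. Thus Theorem \ref{thm:clt} proves the conjecture of B\'ar\'any and Reitzner and the central limit theorem for all convex bodies. The exponent $1/2$ is optimal for face numbers, because they are integers. Together, the three results prove Conjectures 5.1, 5.2, 5.4 and 5.7 and answer Problems 5.3 and 5.6 of \cite{BGT}.

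Several of our tools are adapted from earlier work. Lemma \ref{lem:caps} is a continuous form of the economic cap covering \cite{BL}, and we use it as in the witness--collector method of \cite{DGG}. The local construction for the variance lower bound follows the idea of \cite{BR1,Re2}. Parabolic rescaling is used for smooth bodies in \cite{CY1}. A second-order Poincar\'e inequality is combined with cap estimates in the plane in \cite{Th}. The main new ingredient is Proposition \ref{prop:hardy}, which controls the overlap of caps in every dimension.

Section \ref{sec:prelim} collects preliminaries, Section \ref{sec:geom} contains the geometry, and Section \ref{sec:proofs} proves the results. Section \ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $|A|$ for Lebesgue measure, $h_K$ for the support function and $Q^\circ$ for the polar body. The origin is placed in the interior of each $K_i$. Constants $c,C$ and those implied by $\lesssim$ and $\asymp$ may change from line to line. Unless stated otherwise, they depend only on the $d_i$ and $\beta_i$, on upper and lower bounds for the $g_i$, and on the radii of centred balls inside and around the $K_i$. For the uniform distribution we take $m=1$. By affine invariance and John's theorem, the constants then depend only on $d$.

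Every $x\in K_i\setminus\{0\}$ has the form $(1-\vartheta)z$ with $z\in\partial K_i$, and then $\vartheta\asymp\delta_i(x)$. For a convex body $Q\subset\RR^d$ with centroid $y$ we use the standard facts $y-Q\subset d(Q-y)$ and $|Q-Q|\asymp|Q|$. If $Q=-Q$, then $|Q||Q^\circ|\asymp1$. See \cite{Schn} for these. A non-negative kernel is called \emph{bounded} if it defines a bounded operator between the $L^2$-spaces of Lebesgue measure. All finite point sets are in general position, which holds almost surely. A simplex of dimension less than $d$ counts as one of its own faces.

\subsection{Poisson functionals}

Let $\eta$ be a Poisson process with intensity measure $\rho$ and let $F=F(\eta)$ be square integrable. Put $D_xF:=F(\eta\cup\{x\})-F(\eta)$, $D^2_{x,y}F:=D_xD_yF$ and
\[
E_1:=\int\EE(D_xF)^2\,\rho(\dd x),\qquad E_2:=\iint\EE(D^2_{x,y}F)^2\,\rho(\dd x)\rho(\dd y).
\]
Assume $0<E_1<\infty$. The Fock space representation \cite[Ch.~18]{LP} provides $a_k\ge0$ with $\Var F=\sum_{k\ge1}a_k$, $E_1=\sum ka_k$ and $E_2=\sum k(k-1)a_k$. The Cauchy--Schwarz inequality gives
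\begin{equation}\label{eq:poincare}
\frac{E_1^2}{E_1+E_2}\le\Var F\le E_1 .
\end{equation}
The lower bound is a form of the reverse Poincar\'e inequality of Schulte and Trapp \cite{ST}.

Let $\eta^u$ arise from $\eta$ by keeping each point with probability $u$ and adding an independent Poisson process with intensity measure $(1-u)\rho$. By \cite[Thm.~20.2]{LP},
\begin{equation}\label{eq:mehler}
\Var F=\int\int_0^1\EE\big[D_xF(\eta)\,D_xF(\eta^u)\big]\,\dd u\,\rho(\dd x).
\end{equation}
The integrand is non-negative, since its two factors are independent and identically distributed given the retained points.

Finally, we use Trauthwein's refinement \cite[Thm.~3.4, $p=2$]{Tr} of the second-order Poincar\'e inequality of \cite{LPS}. For $\sigma^2:=\Var F$ and $q\in(0,1]$,
\begin{equation}\label{eq:second}
d_W\Big(\frac{F-\EE F}\sigma,Z\Big)\lesssim\frac{\sqrt{\Delta_1}+\sqrt{\Delta_2}}{\sigma^2}+\frac1{\sigma^{2+q}}\int\EE|D_xF|^{2+q}\,\rho(\dd x),
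\end{equation}
where, with $\|Y\|_p:=(\EE|Y|^p)^{1/p}$,
\[
\Delta_1:=\int\Big(\int\|D_yF\|_4\|D^2_{x,y}F\|_4\,\rho(\dd y)\Big)^2\rho(\dd x),\qquad
\Delta_2:=\int\Big(\int\|D^2_{x,y}F\|_4^2\,\rho(\dd y)\Big)^2\rho(\dd x).
\]

\section{Geometric estimates}\label{sec:geom}

\subsection{Caps, boxes and Macbeath regions}

The following notation applies to $K$ and, with an index $i$, to each $K_i$. For $w\in\RR^d$ and $x\in\inn K$ let
\[
\phi_w(x):=h_K(w)-\langle w,x\rangle,\qquad C_w:=\{y\in K:\phi_w(y)\le1\},\qquad M(x):=(K-x)\cap(x-K).
\]
Every cap with interior points is of the form $C_w$, and $v(x)=\mu(x+M(x))$. For $w=(w_1,\dots,w_m)$ the \emph{box} $B_w:=\prod_iC^i_{w_i}$ satisfies $C_w\subset B_w\subset C_{w/m}$. Put
\[
V(w):=|B_w|,\qquad b(w):=\mu(B_w),\qquad\tau(\dd w):=V(w)\,\dd w .
\]
The objects $M,v,V,b,\tau$ are the products of their counterparts in the factors. The measure $\tau$ counts, roughly speaking, essentially different caps. For $L\ge1$ the box $B_{w/L}$ lies in a translate of $LB_w$. Moreover,
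\begin{equation}\label{eq:MinB}
x\in B_w\quad\Longrightarrow\quad x+M(x)\subset B_{w/2}.
\end{equation}

\begin{lemma}\label{lem:weight}
Let $Q\subset K_i$ be a convex body, $\delta_Q:=\max_Q\delta_i$ and $\eps>0$. Then
\[
\mu_i(Q)\asymp\delta_Q^{\beta_i}|Q|\qquad\text{and}\qquad\mu_i(Q\cap\{\delta_i\le\eps\delta_Q\})\lesssim\eps^{1+\beta_i}\mu_i(Q).
\]
If $Q'\subset Q\subset K$ are products of convex bodies in the factors, then
\begin{equation}\label{eq:Ainf}
(|Q'|/|Q|)^C\lesssim\mu(Q')/\mu(Q)\lesssim(|Q'|/|Q|)^c .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta_i(y)=\delta_Q$ with $y\in Q$, and let $\eps<1$. By concavity, $\delta_i\ge\eps\delta_Q$ on $y+(1-\eps)(Q-y)$. Hence $|Q\cap\{\delta_i\le\eps\delta_Q\}|\le d_i\eps|Q|$, and the first two claims follow since $\beta_i>-1$. For $Q'\subset Q\subset K_i$ the same bound gives $|Q'|/|Q|\lesssim\delta_{Q'}/\delta_Q\le1$. Inserting this into the first claim proves \eqref{eq:Ainf} for one factor, and we multiply over the factors.
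\end{proof}

In particular, $b(w/L)\asymp b(w)$ for fixed $L$. Put $t(w):=\min\{1,1/\|w\|\}$. On $C_w^i$ we have $\delta_i\lesssim t(w)$. This order is attained at $(1-ct(w))z$, where $z$ maximises $\langle w,\cdot\rangle$ on $K_i$. On $x+M_i(x)$ we have $\delta_i\le2\delta_i(x)$. Therefore
\begin{equation}\label{eq:bv}
b_i(w)\asymp t(w)^{\beta_i}V_i(w),\qquad v_i(x)\asymp\delta_i(x)^{\beta_i}|M_i(x)| .
\end{equation}

\begin{lemma}\label{lem:caps}
Let $x\in\inn K$, $s>0$ and $L\ge1$.
\begin{itemize}
\item[(a)] Every cap $Q$ of $K$ with interior points satisfies $\tau\{w:B_{2mw}\subset Q\subset B_w\}\gtrsim1$.
\item[(b)] We have $|\{w:x\in B_w\}|\asymp|M(x)|^{-1}$. If $x\in B_w$, then $v(x)\lesssim b(w)$. Moreover,
\[
\tau\{w:x\in B_w,\ b(w)\le s\}\lesssim(s/v(x))^C .
\]
\item[(c)] There is $w$ with $x\in C_w\subset x+(2d+1)M(x)$, and hence $\mu(C_w)\lesssim v(x)$.
\item[(d)] We have $\mu\{v\le Ls\}\lesssim L\,\mu\{v\le s\}$ and $\int\one\{b\le s\}\,b\,\dd\tau\lesssim\mu\{v\le s\}$.
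\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $Q=C_{w_0}$, let $z\in Q$ be a zero of $\phi_{w_0}$, and let $q\in\frac14(Q-Q)^\circ$. For $y\in K$ the point $z+(y-z)/\max\{1,\phi_{w_0}(y)\}$ lies in $Q$. So $|\langle q,y-z\rangle|\le\frac14\max\{1,\phi_{w_0}(y)\}$. The minimum of $\phi_{w_0}-\langle q,\cdot-z\rangle$ on $K$ therefore lies in $[-\frac14,0]$, and subtracting this minimum gives $\phi_{w_0+q}$. It follows that $\phi_{w_0+q}\le\frac32$ on $Q$ and $\phi_{w_0+q}>\frac34$ on $K\setminus Q$. Thus $w:=\frac23(w_0+q)$ satisfies $B_{2mw}\subset C_{2w}\subset Q\subset C_w\subset B_w$. These vectors $w$ form a set of $\tau$-measure $\gtrsim|Q||(Q-Q)^\circ|\gtrsim1$.

(b) The set in question is $\prod_iP_i$ with $P_i:=(K_i-x_i)^\circ$, and $P_i\subset M_i(x_i)^\circ\subset P_i-P_i$. This gives the first claim. If $x\in B_w$, then \eqref{eq:MinB} and \eqref{eq:Ainf} give $v(x)\lesssim b(w)$ and $V(w)\lesssim(b(w)/v(x))^C|M(x)|$. The last claim follows.

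(c) Let $w$ be the centroid of $P:=(K-x)^\circ$, so that $x\in C_w$. For $y\in C_w$, the linear function $\langle\cdot,y-x\rangle$ is at most $1$ on $P$ and at least $-1$ at the centroid. It is therefore at least $-1-2d$ on $P$. This means that $y-x\in(2d+1)M(x)$. Now apply \eqref{eq:Ainf}.

(d) For $\eps\in(0,1)$ we move the first block $x_1=(1-\vartheta)z$ to $\tilde x_1:=(1-\eps\vartheta)z$. This map is injective, and it multiplies $\mu$-measure by at least $c\eps^{1+\beta_1}$. Choose $w$ by (c), applied to $K_1$ and $x_1$. Since $\|\tilde x_1-x_1\|\lesssim\delta_1(x_1)\lesssim t(w)$, we have $\tilde x_1\in C^1_{cw}$. Hence $\tilde x_1+M_1(\tilde x_1)\subset C^1_{cw/2}\cap\{\delta_1\le C\eps t(w)\}$. Lemma \ref{lem:weight} gives $v_1(\tilde x_1)\lesssim\eps^{1+\beta_1}b_1(w)\lesssim\eps^{1+\beta_1}v_1(x_1)$. The choice $\eps^{1+\beta_1}=c/L$ proves the first claim.

Next, let $y$ be the centroid of $B_w$ and put $B_w^*:=y+\frac12(B_w-y)$. For $x\in B^*_w$ we have $M(x)\supset\frac1{2d}(B_w-y)$. By \eqref{eq:MinB} and \eqref{eq:Ainf}, $v(x)\asymp b(w)\asymp\mu(B_w^*)$. Fubini's theorem and (b) now give
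\[
\int\one\{b\le s\}\,b\,\dd\tau\lesssim\int_{\{v\le Cs\}}\tau\{w:x\in B_w,\ b(w)\le Cv(x)\}\,\mu(\dd x)\lesssim\mu\{v\le s\}.\qedhere
\]
\end{proof}

\subsection{A Hardy inequality for caps}

We begin in dimension one. The model case is the kernel $\one\{xw\le1\}$ on $(0,\infty)^2$, whose boundedness is Hardy's inequality.

\begin{lemma}\label{lem:1d}
Let $\varphi_1$ and $\varphi_2$ be continuous convex functions, on a compact interval and on $\RR$ respectively, such that $G(x,w):=\varphi_1(x)+\varphi_2(w)-xw\ge0$. Put $X(w):=\{x:G(x,w)\le2\}$ and $\pi(x,w):=\dist(x,\partial X(w))/|X(w)|$. Then the kernel $\one\{x\in\inn X(w)\}\,\pi(x,w)^{-1/5}$ is bounded, with norm at most an absolute constant.
\end{lemma}

\begin{proof}
Put $Y(x):=\{w:G(x,w)\le2\}$. Both $X(w)$ and $Y(x)$ are intervals. The identity
\[
G(x,w)+G(x',w')+(x-x')(w-w')=G(x,w')+G(x',w)
\]
shows that $(x-x')(w-w')\ge-4$ for any two points of $\{G\le2\}$. Let $x\in\inn X(w)$. Comparing the points of $\{x\}\times Y(x)$ with the two endpoints of $X(w)\times\{w\}$, and conversely, we get
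\[
|Y(x)|\le\frac8{\dist(x,\partial X(w))},\qquad|X(w)|\le\frac8{\dist(w,\partial Y(x))}.
\]
Consequently,
\[
\int_{X(w)}\pi^{-2/5}|Y(x)|^{1/2}\,\dd x\lesssim|X(w)|^{1/2},\qquad\int_{Y(x)}|X(w)|^{1/2}\,\dd w\lesssim|Y(x)|^{1/2}.
\]
For $f,g\ge0$ write $\pi^{-1/5}f(w)g(x)$ as the product of $\pi^{-1/5}f(w)(|Y(x)|/|X(w)|)^{1/4}$ and $g(x)(|X(w)|/|Y(x)|)^{1/4}$. The Cauchy--Schwarz inequality on the support of the kernel completes the proof.
\end{proof}

\begin{proposition}\label{prop:hardy}
There is $\gamma_0>0$ such that, for all measurable $f\ge0$,
\begin{equation}\label{eq:hardy}
\int_K\bigg(\int\one\{x\in B_w\}\Big(\frac{b(w)}{v(x)}\Big)^{\gamma_0}f(w)\,\tau(\dd w)\bigg)^2\mu(\dd x)\lesssim\int f^2\,b\,\dd\tau .
\end{equation}
The same holds with $0$ in place of $\gamma_0$. For each $i$, the kernel $\one\{x\in C^i_w\}$ is bounded.
\end{proposition}

\begin{proof}
All objects factorise, and $b_i(w)\gtrsim v_i(x)$ for $x\in C_w^i$. So it suffices to treat one factor. We drop the index $i$ and allow $d=1$. In this proof subscripts denote coordinates.

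\emph{Part 1: the kernel $k_1:=\one\{x\in C_w\}(V(w)/|M(x)|)^{1/(5d^2)}$ is bounded.}
For $0\le l\le d$ let $\phi^l_w(x)$ be the minimum of $\phi_w$ over all $y\in K$ with $y_{\le l}=x_{\le l}$. This is a convex function of $x_{\le l}$, and $0=\phi_w^0\le\dots\le\phi_w^d=\phi_w$. Let $h_l(x_{\le l},w_{>l})$ be the maximum of $\sum_{k>l}w_ky_k$ over the same points $y$. Then
\[
G_l:=\phi_w^l(x)-\phi_w^{l-1}(x)=-h_l(x_{\le l},w_{>l})+h_{l-1}(x_{<l},w_{\ge l})-x_lw_l\ge0 .
\]
So $G_l$ depends only on $(x_{\le l},w_{\ge l})$. As a function of $(x_l,w_l)$ it satisfies the hypothesis of Lemma \ref{lem:1d}. Let $X_l$ and $\pi_l$ be the associated interval and relative position. The kernel
\begin{equation}\label{eq:prodkernel}
\prod_{l=1}^d\one\{x_l\in\inn X_l\}\,\pi_l^{-1/5}
\end{equation}
is bounded. Indeed, its operator is a composition of $d$ bounded operators. The $l$-th of them replaces the variable $w_l$ by $x_l$ while $x_{<l}$ and $w_{>l}$ are held fixed.

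Now let $x\in C_w\cap\inn K$. Then $G_l\le1$, so $x_l\in\inn X_l$ for all $l$. Put $\eps:=\min_l\pi_l$ and $Q:=C_{w/2}$. Let $y\in Q$ with $y_{<l}=x_{<l}$. Then $y_l\in X_l$, and so $x_l-\eps(y_l-x_l)\in X_l$. At this value of the $l$-th coordinate we have $\phi^l_w\le3$, while $\phi^l_w\le1$ at $x_l$. By convexity there is $z\in Q$ with
\[
z_{<l}=x_{<l},\qquad z_l-x_l=-\tfrac\eps2(y_l-x_l).
\]
The point $(z+\frac\eps2y)/(1+\frac\eps2)\in Q$ shares its first $l$ coordinates with $x$.

Let $\ell$ be a linear function with $\ell\le1$ on $Q-x$, and put $n_l:=\max\{-\ell(y-x):y\in Q,\ y_{\le l}=x_{\le l}\}$. The point just found shows that $-\frac\eps2\ell(y-x)\le(1+\frac\eps2)n_l+1$. Hence $n_{l-1}+1\le\frac4\eps(n_l+1)$. As $n_d=0$, we obtain $n_0\le(4/\eps)^d$. Since $\ell$ was arbitrary, $(\eps/4)^d(x-Q)\subset Q-x$. Thus $(\eps/4)^d(Q-x)\subset M(x)$ and $V(w)\le(4/\eps)^{d^2}|M(x)|$. So $k_1$ is at most a constant multiple of \eqref{eq:prodkernel}. By \eqref{eq:MinB}, the kernel $\one\{x\in C_w\}\lesssim k_1$ is bounded as well.

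\emph{Part 2: the kernel $k_2:=\one\{x\in C_w\}(t(w)/\delta(x))^a$ is bounded for each $a<1/2$.}
Write $x=(1-\vartheta)z$ and let $L\ge1$. On $\{\vartheta\le1/(2L)\}$ the map $x\mapsto x':=(1-L\vartheta)z$ is injective and has Jacobian $\gtrsim L$. If $x\in C_w$ and $\vartheta\le t(w)/(2L)$, then $\|x'-x\|\lesssim t(w)$, so $x'\in C_{cw}$. After changing variables, Part 1 shows that the kernel $\one\{x\in C_w,\ \vartheta\le t(w)/(2L)\}$ has norm $\lesssim L^{-1/2}$. Since $\vartheta\asymp\delta(x)\lesssim t(w)$ on $C_w$, summation over $L=1,2,4,\dots$ proves the claim.

\emph{Part 3.} Substitute $\tilde f=fVt^{\beta/2}$ and use \eqref{eq:bv}. Then \eqref{eq:hardy} becomes the boundedness of
\[
\one\{x\in C_w\}\Big(\frac{V(w)}{|M(x)|}\Big)^{\gamma_0}\Big(\frac{t(w)}{\delta(x)}\Big)^{\beta\gamma_0-\beta/2}.
\]
This kernel equals $k_1^uk_2^{1-u}$ with $u=5d^2\gamma_0$ and $a=(\beta\gamma_0-\beta/2)/(1-u)$. As $\beta>-1$, we have $a<1/2$ for small $\gamma_0$. By H\"older's inequality, a geometric mean of bounded kernels is bounded.
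\end{proof}

\subsection{The wet part}

To treat face numbers and volume together, let $\mu'=\bigotimes_i\mu_i'$ be either $\mu$ or Lebesgue measure on $K$. Write the density of $\mu_i'$ as $g_i'\delta_i^{\beta_i'}$, and put
\[
p_i:=(1+\beta_i')/\alpha_i,\qquad p:=\min_ip_i .
\]
Whenever $\mu'$ is in use, $I$ denotes the set $\{i:p_i=p\}$, and $J$, $r$ and the limit model are defined accordingly. For $\mu'=\mu$ we have $p_i=1-\theta_i$, so this is the earlier notation. For Lebesgue measure we have $p=1/\alpha$ and $I=I'$.

\begin{lemma}\label{lem:wet}
For $R\ge1$ let $E_R$ be the set of all $x$ such that $\delta_i(x_i)^{\alpha_i}\ge Rv_i(x_i)$ for some $i\in I$ or $v_i(x_i)\le1/R$ for some $i\in J$. Then, for $0<s\le1$,
\[
\mu'\{v\le s\}\lesssim s^p\ln^{r-1}(2/s),\qquad\mu'(E_R\cap\{v\le s\})\lesssim R^{-c}s^p\ln^{r-1}(2/s).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:onefactor}
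\mu_i'\{v_i\le s\}\lesssim s^{p_i},\qquad\mu_i'\{v_i\le s,\ \delta_i^{\alpha_i}\ge Rv_i\}\lesssim R^{-c}s^{p_i}.
\end{equation}
For $d_i=1$ this is clear, since $v_i\asymp\delta_i^{\alpha_i}$. Let $d_i\ge2$. If $\delta_i(x)\ge t$ and $x\in C_w^i$, then $\|w\|\le1/t$. We apply the bounded kernel $\one\{x\in C_w^i\}$ to the function $\one\{\|w\|\le1/t\}$. With Lemma \ref{lem:caps}(b) this gives
\[
\int_{\{\delta_i\ge t\}}|M_i(x)|^{-2}\,\dd x\lesssim t^{-d_i}.
\]
By \eqref{eq:bv} and Markov's inequality, $\mu_i'\{v_i\le s,\ t\le\delta_i\le2t\}\lesssim s^2t^{\beta_i'-2\beta_i-d_i}$. The exponent of $t$ is negative. Summing over dyadic $t\ge(Rs)^{1/\alpha_i}$ yields $\mu_i'\{v_i\le s,\ \delta_i^{\alpha_i}\ge Rs\}\lesssim R^{-c}s^{p_i}$. Also $\mu_i'\{\delta_i^{\alpha_i}\le s\}\lesssim s^{p_i}$. This gives the first bound in \eqref{eq:onefactor}. The second follows by decomposing the range of $v_i$ dyadically.

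Now split $\{v\le s\}$ according to $2^{-l_i-1}<v_i\le2^{-l_i}$ with integers $l_i\ge0$. Its $\mu'$-measure is at most a constant times
\[
\sum_{l_1+\dots+l_m\ge\log_2(1/s)-m}2^{-\sum_ip_il_i}\lesssim s^p\ln^{r-1}(2/s).
\]
For $E_R$ we change the estimate in one factor. If $i\in I$, we use the second bound in \eqref{eq:onefactor}. If $i\in J$, we use $\mu_i'\{v_i\le\min(s,1/R)\}\lesssim R^{-c}s^{(p+p_i)/2}$, whose exponent still exceeds $p$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Initial preparation}

Let $n$ be large and put $\rho:=n\mu$. We regard $F=F_j$ as a function of the point set, keeping the factor $n$ in $F_d$ fixed. For a small constant $c_*>0$, chosen in the next proof, define
\[
\psi(w):=\one\{nb(w)\ge1\}e^{-c_*nb(w)},\qquad\Lambda(x,y):=\int\one\{x,y\in B_w\}\,\psi(w)\,\tau(\dd w),\qquad\Lambda(x):=\Lambda(x,x).
\]

\begin{lemma}\label{lem:moments}
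Let $\omega$ be $\eta_n$, or $\cX_k$ with $n/2\le k\le2n$. For distinct $x,y\in\inn K$,
\[
\|\xi_j(x,\omega)\|_4+\|D_xF(\omega)\|_4\lesssim\Lambda(x),\qquad\|D^2_{x,y}F(\omega)\|_4\lesssim\Lambda(x,y).
\]
\end{lemma}

\begin{proof}
Let $\cH(x,y)$ be the family of closed half-spaces that contain $x$, $y$ and at most $d$ points of $\omega$. Put
\[
\Xi(x,y):=\#\{H\cap\omega:H\in\cH(x,y)\}+\rho\Big(\bigcup_{H\in\cH(x,y)}H\Big).
\]
We claim that $\xi_j(x,\omega)+|D_xF|\lesssim\Xi(x,x)$ and $|D^2_{x,y}F|\lesssim\Xi(x,y)$. If $\#\omega\le d$, then $\Xi\ge n$ and this is trivial. So let $\#\omega>d$.

For a set $G$ of between $1$ and $d$ points, let $N_G$ be the convex set of affine functions that vanish on $G$ and are positive on $\omega\setminus G$. The set $G$ spans a face of the hull of $\omega'\supset\omega\cup G$ exactly if some $\ell\in N_G$ is positive on $\omega'\setminus G$. If the face $G$ is created or destroyed by adding $x$, then $\ell(x)\le0$ for some $\ell\in N_G$. The half-space $H=\{\ell\le0\}$ then lies in $\cH(x,x)$, and $H\cap\omega=G\cap\omega$. This proves the first-order bound for $j<d$.

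Similarly, if some $\ell\in N_G$ has $\ell(x)\le0$ and $\ell(y)\le0$, then $G\cap\omega$ is counted in $\Xi(x,y)$. Suppose there is no such $\ell$. We show that $G$ contributes zero to $D^2_{x,y}F$. If $x\in G$, then every $\ell\in N_G$ is positive at $y$, so adding $y$ has no effect on $G$. The case $y\in G$ is symmetric. If $x,y\notin G$, then the connected set $N_G$ is the union of its relatively open subsets $N_x=\{\ell(x)>0\}$ and $N_y=\{\ell(y)>0\}$. Hence
\[
\one\{N_G\ne\emptyset\}-\one\{N_x\ne\emptyset\}-\one\{N_y\ne\emptyset\}+\one\{N_x\cap N_y\ne\emptyset\}=0 .
\]
For $F_d$ we apply both arguments to $G=\{z\}$ and integrate with respect to $\rho(\dd z)$. The claim is proved.

Call $w$ \emph{admissible} if $x,y\in B_w$, $nb(w)\ge1$, and either $nb(w)\le C$ or $\#(\omega\cap B_{2mw})\le d$. Let $H\in\cH(x,y)$. If $\rho(H)<1$, enlarge $H$ until $\rho(H)=1$. By Lemma \ref{lem:caps}(a), the admissible $w$ with $H\cap K\subset B_w$ have $\tau$-measure $\gtrsim1$. Therefore
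\begin{equation}\label{eq:collect}
\Xi(x,y)\lesssim\int\one\{w\text{ admissible}\}\Big(\big(1+\#(\omega\cap B_w)\big)^d+nb(w)\Big)\,\tau(\dd w).
\end{equation}
In both models the bracket has $L^8$-norm $\lesssim(1+nb(w))^d$, and $\PP(\#(\omega\cap B_{2mw})\le d)\lesssim e^{-cnb(w)}$. The inequalities of Minkowski and Cauchy--Schwarz give $\|\Xi(x,y)\|_4\lesssim\Lambda(x,y)$ if $c_*$ is small enough.
\end{proof}

\begin{lemma}\label{lem:Lambda}
We have $W_n\gtrsim1$ and, for $0<\eps\le1$,
\begin{gather}
\Lambda\lesssim(nv)^{-C}e^{-cnv},\label{eq:L1}\\
\int\big(\Lambda+\Lambda^2+\Lambda^2(nv)^{-2\gamma_0}\big)\,\dd\rho\lesssim W_n,\label{eq:L2}\\
\int_{\{nv\le\eps\}}(1+\Lambda+\Lambda^2)\,\dd\rho\lesssim\eps^{2\gamma_0}W_n .\label{eq:L3}
\end{gather}
Moreover, $\Lambda(\cdot,\cdot)$ is the kernel of an operator on $L^2(\rho)$ of norm $\lesssim1$, and $\int\Lambda(x,y)^2\rho(\dd y)\lesssim\Lambda(x)$.
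\end{lemma}

\begin{proof}
By Lemma \ref{lem:caps}(a) and (b), a cap of measure $c/n$ lies in $\{nv\le1\}$, so $W_n\gtrsim1$. Summing the bound of Lemma \ref{lem:caps}(b) over dyadic $s\gtrsim v(x)$ gives \eqref{eq:L1}. By Lemma \ref{lem:caps}(d),
\[
\int\Lambda\,\dd\rho=\int nb\,\psi\,\dd\tau\lesssim\sum_{k\ge1}e^{-c_*k}\,n\mu\{v\le k/n\}\lesssim W_n .
\]
On the support of $\psi$ we have $1/(nv(x))\le b(w)/v(x)$. So Proposition \ref{prop:hardy} with $f=\psi$ gives the rest of \eqref{eq:L2}. If $nv(x)\le1$, then by Lemma \ref{lem:caps}(c) the point $x$ lies in a cap whose $\rho$-measure is in $[1,C]$. Hence $\Lambda(x)\gtrsim1$ by Lemma \ref{lem:caps}(a), and \eqref{eq:L3} follows from \eqref{eq:L2}.

Finally, let $Sf(x):=\int\one\{x\in B_w\}\psi^{1/2}f\,\dd\tau$. Since $nb\,\psi\lesssim1$, Proposition \ref{prop:hardy} shows that $S:L^2(\tau)\to L^2(\rho)$ has norm $\lesssim1$. Now $\Lambda(\cdot,\cdot)$ is the kernel of $SS^*$. Also $\Lambda(x,\cdot)=Sf_x$, where $f_x(w):=\one\{x\in B_w\}\psi(w)^{1/2}$ satisfies $\int f_x^2\,\dd\tau=\Lambda(x)$.
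\end{proof}

\subsection{Step 1: Orders and normal approximation in the Poisson model}

The Mecke formula gives
\begin{equation}\label{eq:mecke}
\EE F_j=\frac1{j+1}\int\EE\,\xi_j(x,\eta_n)\,\rho(\dd x)\quad(j<d),\qquad\EE F_d=\EE F_0 .
\end{equation}
So Lemmas \ref{lem:moments} and \ref{lem:Lambda} show that $\EE F$, $E_1$ and $E_2$ are all $\lesssim W_n$.

We turn to lower bounds. By \eqref{eq:L3} there is $\eps_0>0$ with $\rho\{\eps_0\le nv\le1\}\ge W_n/2$. Fix $x$ in this set and take $w$ from Lemma \ref{lem:caps}(c). Then $w\ne0$ for $n\ge n_0$. Choose affine coordinates in which $x=0$ and $B_2^d\subset M(x)\subset\sqrt dB_2^d$, and in which the last coordinate $y_d$ is a positive multiple of $\langle w,y-x\rangle$. Then $K\cap\{y_d\ge0\}\subset RB_2^d$ with $R=(2d+1)\sqrt d$. Since $K$ contains the last unit vector, convexity gives $\|y\|\le2R(1+|y_d|)$ for all $y\in K$.

Take a regular $(d-1)$-simplex of circumradius $1/2$ in $\{y_d=-\eps\}$, centred on the last axis. Place balls of radius $\eps'$ around its vertices. We can choose $\eps$ and then $\eps'$, depending only on $d$, so that the following holds for all points $q_1,\dots,q_d$ taken one from each ball. The cone spanned by these points contains $K\cap\{y_d\le-1\}$ in its interior, and the simplex $T:=\co\{0,q_1,\dots,q_d\}$ lies in $\frac34B_2^d$ and has volume at least $c$.

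On $x+\frac34M(x)$ each $\delta_i$ varies by a bounded factor. So the balls and $T$ have $\rho$-measure $\asymp1$. By \eqref{eq:Ainf}, $\rho(K\cap\{y_d\ge-1\})\lesssim1$. Hence, with probability at least $c$, the process $\eta_n$ has exactly one point in each ball, no other point in $\{y_d\ge-1\}$, and some point elsewhere. On this event, adding $x$ attaches $T$ to a single facet of the hull. Therefore $\xi_j(x,\eta_n)\ge1$ and
\[
D_xF_j=\binom dj\quad(j\le d-2),\qquad D_xF_{d-1}=d-1,\qquad D_xF_d=-\rho(T).
\]
Thus $\EE F\gtrsim W_n$ and $E_1\gtrsim W_n$. Now \eqref{eq:poincare} gives $\Var F\asymp W_n$.

Next we apply \eqref{eq:second}. By Lemma \ref{lem:moments} and the last part of Lemma \ref{lem:Lambda}, both $\Delta_1$ and $\Delta_2$ are $\lesssim\int\Lambda^2\dd\rho\lesssim W_n$. By \eqref{eq:L1} there is $q\in(0,1]$ with
\begin{equation}\label{eq:q}
\Lambda^q\lesssim1+(nv)^{-2\gamma_0}.
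\end{equation}
Then $\int\Lambda^{2+q}\dd\rho\lesssim W_n$ by \eqref{eq:L2}, and the Wasserstein distance is $\lesssim W_n^{-q/2}$.

Suppose finally that every $K_i$ is of class $C^2_+$ or an interval, and let the constants depend on the bodies. Then $V_i(w)\asymp t(w)^{(d_i+1)/2}$ and $|M_i(x)|\asymp\delta_i(x)^{(d_i+1)/2}$. If $x\in C_w^i$ and $t\le t(w)\le2t$, then $(1-t)x\in C^i_{cw}$ and $\delta_i((1-t)x)\gtrsim t$. By Lemma \ref{lem:caps}(b), these $w$ have $\tau_i$-measure $\lesssim1$. Since $b_i(w)\asymp t(w)^{\alpha_i}$ and $b_i(w)\gtrsim v_i(x)$, counting dyadic scales in each factor gives
\[
\tau\{w:x\in B_w,\ b(w)\le s\}\lesssim\ln^m(2+s/v(x))\qquad(x\in\inn K).
\]
Hence $\Lambda\lesssim\ln^m(2+1/(nv))$, and \eqref{eq:q} holds with $q=1$. This proves Theorem \ref{thm:clt} in the Poisson model.

\subsection{Step 2: Passage to the binomial model}

Let $X_1,X_2,\dots$ be independent with law $\mu$, and let $\cX_k=\{X_1,\dots,X_k\}$. We realise $\eta_n$ as $\cX_N$, where $N$ is an independent Poisson variable with mean $n$. For $n/2\le k\le2n$ put $Y_k:=F(\cX_{k+1})-F(\cX_k)$. By Lemma \ref{lem:moments} and \eqref{eq:L2},
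\[
\EE Y_k^2\lesssim\int\Lambda^2\,\dd\mu\lesssim\frac{W_n}n,\qquad\big\|\EE[Y_k\mid X_1,\dots,X_k]\big\|_2\lesssim\int\Lambda\,\dd\mu\lesssim\frac{W_n}n .
\]
Splitting each $Y_k$ into its conditional mean and a martingale difference gives
\[
\|F(\cX_k)-F(\cX_n)\|_2\lesssim\big(|k-n|W_n/n\big)^{1/2}+|k-n|W_n/n .
\]
The event $N\notin[n/2,2n]$ has exponentially small probability, and $F(\cX_k)\le n+k^d$. By Lemma \ref{lem:wet}, $W_n\lesssim n^\theta(\ln n)^{r-1}$ with $\theta<1$. Altogether,
\begin{equation}\label{eq:depois}
\|F(\eta_n)-F(\cX_n)\|_2\lesssim n^{-1/4}W_n^{1/2}+n^{-1/2}W_n\lesssim n^{-c}W_n^{1/2}.
\end{equation}
So the means and standard deviations in the two models differ by $O(n^{-c}W_n^{1/2})$. The standardised variables differ in $L^2$ by $O(n^{-c})$, and $n^{-c}\le W_n^{-c}$. This completes the proof of Theorem \ref{thm:clt}. It also shows that Theorem \ref{thm:main} needs to be proved only for $\eta_n$.

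\subsection{Step 3: The local limit}

Fix $j<d$. Let $\Phi_n$ be one of the two functions
\[
\Phi_n^{(1)}(x):=\EE\,\xi_j(x,\eta_n),\qquad\Phi_n^{(2)}(x):=\int_0^1\EE\big[D_xF_j(\eta_n)\,D_xF_j(\eta_n^u)\big]\,\dd u .
\]
Then $0\le\Phi_n\lesssim\Lambda+\Lambda^2$. By Aleksandrov's theorem, almost every $z_i\in\partial K_i$ is \emph{normal}. This means that near $z_i$ the boundary is the graph of $\frac12\langle Q_iy,y\rangle+o(\|y\|^2)$ over the tangent hyperplane, with $\det Q_i=\kappa_i(z_i)$. Let $h(z_i)$ be the distance from this hyperplane to the origin. For $i\in I$ we use the coordinates $x_i=(1-t_i/h(z_i))z_i$. In these coordinates $\dd x_i=(1-t_i/h(z_i))^{d_i-1}\dd t_i\,\dd z_i$ and $\delta_i(x_i)\asymp t_i$, and $\delta_i(x_i)/t_i\to1$ as $t_i\to0$.

\begin{lemma}\label{lem:local}
Fix $a>0$, $x_J\in\inn K_J$ and normal points $z_i$, $i\in I$. Let $x=x(n)$ be given by depths $t_i\to0$ with $n\prod_{i\in I}t_i^{\alpha_i}=a$. If some $\kappa_i(z_i)$ vanishes, then $\Phi_n(x)\to0$. Otherwise
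\[
\Phi_n(x)\to\Phi(\lambda,x_J),\qquad\lambda:=a\prod_{i\in I}g_i(z_i)\kappa_i(z_i)^{-1/2},
\]
where the function $\Phi$ depends only on the limit model. In the first of the two cases, $\Phi^{(1)}(\lambda,x_J)=\EE\,\xi_j((\be,x_J),\zeta_\lambda)$.
\end{lemma}

\begin{proof}
For each $\eps>0$, the body $K_i$ contains near $z_i$ the paraboloid with matrix $Q_i+\eps\,\mathrm{Id}$. By \eqref{eq:bv}, $\liminf v_i(x_i)/t_i^{\alpha_i}\gtrsim\det(Q_i+\eps\,\mathrm{Id})^{-1/2}$. If a curvature vanishes, then $nv(x)\to\infty$, and \eqref{eq:L1} gives the claim.

Now let all $Q_i$ be invertible. Constants may depend on the fixed data. Let $\Psi_n$ be the inverse of the affine map that is the identity on the blocks in $J$ and is
\[
(y_i,s_i)\mapsto z_i+\sqrt{t_i}\,Q_i^{-1/2}y_i+s_i(x_i-z_i)
\]
on the block $i\in I$. The latter map has Jacobian $t_i^{(d_i+1)/2}\kappa_i(z_i)^{-1/2}$. We have $\Psi_nx=\bar x:=(\be,x_J)$. Put $U_T:=\{s_i\le T\text{ for all }i\in I\}$ for $T>2$. Then $\Psi_nK\cap U_T\to\Pi\cap U_T$ in the Hausdorff metric.

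The slopes of $\partial K_i$ near $z_i$ tend to zero. So $\delta_i/t_i$, written in the new coordinates, tends to $s_i-\|y_i\|^2/2$ on $\inn\Pi_i$. The density of the image of $\rho$ thus converges almost everywhere to the density of $\lambda\nu$. It is uniformly integrable on $U_T$ by Lemma \ref{lem:weight}. So the measures converge in total variation on $U_T$. For each $T$ we can therefore couple $\Psi_n\eta_n$ and $\zeta_\lambda$ so that they agree on $U_T$ with probability tending to one. Moreover, $\Psi_n(x+M(x))$ lies between two fixed balls around $\bar x$, and $nv(x)\asymp1$.

Let $\cS_n$ consist of the facets of $\co(\eta_n\cup\{x\})$ that contain $x$ and the facets of $\co\eta_n$ that are visible from $x$. We regard its members as sets of $d$ points. Suppose $\#\eta_n>d$. Then $\xi_j(x,\eta_n)$ is the number of $(j+1)$-sets that contain $x$ and lie in a member of $\cS_n$. Also, $D_xF_j$ is the number of $(j+1)$-sets lying in a member of the first kind, minus the number lying in a member of the second kind. So both quantities are functions of the combinatorial type of $\cS_n$.

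Each member of $\cS_n$ bounds a closed half-space $H\ni x$ whose interior is free of points. Let $\cS_n^T$ consist of the members with $\Psi_n(H\cap K)\subset U_T$. Define $\cS$ and $\cS^T$ in the same way from $\zeta_\lambda$, $\bar x$ and $\Pi$. These truncated families depend only on the points in $U_T$. For all but countably many $T$, almost surely no half-space spanned by points of $\zeta_\lambda\cup\{\bar x\}$ has $\sup_{H\cap\Pi}\max_is_i=T$. For such $T$, Hausdorff convergence and the coupling give $\PP(\Psi_n\cS_n^T=\cS^T)\to1$.

Suppose $H$ belongs to a member of $\cS_n\setminus\cS_n^T$, and let $B_w\supset H\cap K$. Then $B_{w/2}$ contains $x+M(x)$ and a point outside $\Psi_n^{-1}U_T$. Hence $V(w)\gtrsim T|M(x)|$, and $nb(w)\gtrsim T^c$ by \eqref{eq:Ainf}. We restrict the integral in \eqref{eq:collect} to these $w$ and use Lemma \ref{lem:caps}(b). This shows that $\EE\#(\cS_n\setminus\cS_n^T)\to0$ as $T\to\infty$, uniformly in large $n$.

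A half-space that contains $\bar x$ and meets $\Pi$ in an unbounded set contains a cylinder in some $s_i$-direction. It therefore has infinite $\nu$-measure. So $\cS=\bigcup_T\cS^T$ almost surely, and $\cS$ is finite by Fatou's lemma. It follows that the combinatorial type of $\cS_n$ converges in distribution to that of $\cS$.

The pair $(\eta_n,\eta_n^u)$ is built from three independent Poisson processes. Coupling each of them as above gives joint convergence for the pair. The fourth moments are bounded by Lemma \ref{lem:moments} and \eqref{eq:L1}. So the expectations converge, and dominated convergence handles the integral over $u$.
\end{proof}

\subsection{Step 4: Conclusion}

We treat three cases at once. In the first two, $\mu'=\mu$ and $\Phi_n$ is $\Phi_n^{(1)}$ or $\Phi_n^{(2)}$. In the third, $\mu'$ is Lebesgue measure and $\Phi_n(x)=\EE\,\xi_0(x,\eta_n)=\PP(x\notin\co\eta_n)$. With $N_n:=n^{-p}(\ln n)^{r-1}$, we claim that
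\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\frac1{N_n}\int\Phi_n\,\dd\mu'=\frac1{(r-1)!}\prod_{i\in I}\bigg(\frac1{\alpha_i}\int_{\partial K_i}g_i'g_i^{-p}\kappa_i^{p/2}\,\dd z\bigg)\int_{K_J}\int_0^\infty\Phi(\lambda,x_J)\lambda^{p-1}\,\dd\lambda\,\mu_J'(\dd x_J).
\end{equation}

We replace the depths by $a:=n\prod_{i\in I}t_i^{\alpha_i}$ and by $l_i:=-\alpha_i\ln t_i/\ln n$ for all but one $i\in I$. Then
\[
\mu'(\dd x)=\frac{N_n}{\prod_{i\in I}\alpha_i}\,G_n\,a^{p-1}\,\dd a\,\dd l\,\prod_{i\in I}\dd z_i\;\mu_J'(\dd x_J),
\]
where $G_n$ is bounded and tends to $\prod_{i\in I}g_i'(z_i)$ when all $t_i\to0$. For fixed $a$, the range of $l$ lies in $\{\|l\|\le C(1+|\ln a|)\}$. It converges to the simplex $\{l_i>0,\ \sum l_i<1\}$, which has volume $1/(r-1)!$. At each point of this simplex all $t_i$ tend to zero. So Lemma \ref{lem:local} gives the pointwise limit of the integrand almost everywhere. After the substitution $a\mapsto\lambda$, the integral of this limit is the right side of \eqref{eq:limit}. Fatou's lemma gives the lower bound in \eqref{eq:limit}.

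For the upper bound fix $\eps\in(0,1)$ and $R\ge1$. The region $\{nv<\eps\}$ contributes $\lesssim\eps^cN_n$ to $\int\Phi_n\dd\mu'$. In the first two cases this follows from \eqref{eq:L3} and Lemma \ref{lem:wet}. In the third it follows from $\Phi_n\le1$ and Lemma \ref{lem:wet}. The region $\{nv>1/\eps\}$ also contributes $\lesssim\eps^cN_n$, by \eqref{eq:L1} and Lemma \ref{lem:wet}. In between, $\Phi_n\le C(\eps)$, so the part lying in $E_R$ contributes at most $C(\eps)R^{-c}N_n$. On what remains we have $a\lesssim R^m/\eps$, so the integrand has an integrable majorant in the new coordinates. The reverse Fatou lemma applies there. Letting $R\to\infty$ and then $\eps\to0$ proves \eqref{eq:limit}. The same estimates show that the limit is finite.

By \eqref{eq:mecke} and \eqref{eq:mehler}, the first two cases of \eqref{eq:limit} give the two limits in Theorem \ref{thm:main} and formula \eqref{eq:cj}. The constants do not depend on $K_i$ and $g_i$ for $i\in I$. So, to see that they lie in $(0,\infty)$, we may take these factors to be balls, for which $\Omega_i>0$. Finiteness has just been shown. By Lemma \ref{lem:caps}(c) we have $\PP(x\notin\co\eta_n)\ge e^{-Cnv(x)}$, so $\Phi^{(1)}>0$ for $j=0$ and hence $c_0>0$. Theorem \ref{thm:clt} gives $\EE F_j\asymp\Var F_j\asymp\EE F_0$, so all $c_j$ and $\sigma_j^2$ are positive. This proves Theorem \ref{thm:main}.\qed

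\subsection{Proof of Corollary \ref{cor:main}}

In the Poisson model, part (B) is the third case of \eqref{eq:limit}. The constant is positive and finite for the reasons just given. The missed volume decreases when points are added. So its binomial expectation lies between the Poisson expectations with intensities $n\pm\lceil n^{2/3}\rceil$, up to an error $O(e^{-cn^{1/3}})$. This proves (B).

For (A), the multivariate Mecke formula gives
\[
\EE\,\xi_{d-1}((\be,x_J),\zeta_\lambda)=\frac{\lambda^{d-1}}{(d-1)!}\int_{\Pi^{d-1}} e^{-\lambda\nu(H)}\,\nu(\dd x_2)\cdots\nu(\dd x_d).
\]
Inserting this into \eqref{eq:cj} and integrating over $\lambda$ yields the first formula.

Now let $J=\emptyset$. For $a_i>0$ and $u_i\in\RR^{d_i-1}$ consider the map
\[
\mathsf g:(y_i,s_i)_{i\le m}\mapsto\big(u_i+\sqrt{a_i}\,y_i,\ a_is_i+\sqrt{a_i}\langle u_i,y_i\rangle+\|u_i\|^2/2\big)_{i\le m}.
\]
These maps form a group. It acts simply transitively on $\inn\Pi$ and on the half-spaces of finite positive $\nu$-measure. The map $\mathsf g$ multiplies $\nu$-measure by $\chi(\mathsf g):=\prod_ia_i^{\alpha_i}$. A right Haar measure is $\dd\mathsf g:=\prod_ia_i^{-1}\dd a_i\,\dd u_i$. Since $\alpha_i\theta=(d_i-1)/2$, the measure $\chi^{-\theta}\dd\mathsf g$ is a left Haar measure.

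Let $H_0:=\{\sum_is_i\le1\}$ and $\nu_0:=\nu(H_0)$. Integrating $e^{-\sum_is_i}$ in two ways gives
\[
\nu_0\,\Gamma(\bar\alpha+1)=(2\pi)^{(d-m)/2}\prod_i\Gamma(\beta_i+1).
\]
If we disintegrate $\nu$ with respect to $\sum_is_i$, the slice at level $1$ is $\bar\alpha\nu_0$ times the law of $Z_1$. The half-space $\mathsf gH_0$ is given by
\[
\sum_ia_i^{-1}\big(s_i-\langle u_i,y_i\rangle+\|u_i\|^2/2\big)\le1 .
\]
At the identity, the gradient of the left side with respect to $(u_i,a_i)_{i}$ is $-(y_i,s_i)_i$. We use the coarea formula at the identity and extend by equivariance. This gives the Blaschke--Petkantschin type formula
\[
\int f\,\dd\nu^d=(\bar\alpha\nu_0)^d\int\EE\big[f(\mathsf gZ_1,\dots,\mathsf gZ_d)\,|\det(Z_1,\dots,Z_d)|\big]\,\chi(\mathsf g)^{d-\theta}\,\dd\mathsf g .
\]
It holds for every $f\ge0$ supported on $d$-tuples that span the boundary of a half-space $H$ of finite measure.

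Take $f=\varphi(x_1)\nu(H)^{\theta-d}$, where $\varphi\ge0$ satisfies $\int\varphi(\mathsf g\be)\,\dd\mathsf g=1$. By right invariance, the right side equals $\bar\alpha^{\,d}\nu_0^\theta\,\EE|\det(Z_1,\dots,Z_d)|$. On the left side write $x_1=\mathsf g\be$. The integral of $\nu(H)^{\theta-d}$ over $x_2,\dots,x_d$ is $\chi(\mathsf g)^{\theta-1}\mathcal I$, and $\chi(\mathsf g)^{\theta-1}\nu(\dd x_1)=\dd\mathsf g$ because $\alpha_i(1-\theta)=1+\beta_i$. So the left side equals $\mathcal I$, which proves \eqref{eq:balanced}.\qed

\section{Open problems}\label{sec:open}

The exponent $\gamma$ that we obtain for general bodies is small, and we make no claim that it is sharp. In the plane the optimal exponent is $1/2$ \cite{Th}.

\begin{problem}
Find the best $\gamma$ in Theorem \ref{thm:clt} for arbitrary convex bodies in dimension $d\ge3$. Does $\gamma=1/2$ hold in the binomial model for all products of smooth bodies?
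\end{problem}

Our constants are given as integrals. For the uniform distribution on the cube, \eqref{eq:balanced} contains the mean volume of a random simplex in a simplex, so a simple general formula is not to be expected.

\begin{problem}
Evaluate $c_j$ in closed form for the uniform distributions on $B_2^2\times[-1,1]$ and $B_2^2\times B_2^2$.
\end{problem}

We have not treated the general $T$-functional of \cite[Problem 5.5]{BGT}. Nor have we treated the limiting case $\beta_i=-1$, in which a factor is sampled on its boundary.

\end{document}
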